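\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Exa}[Thm]{Example}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\def\fA{\mathfrak A}
\def\fG{\mathfrak G}
\def\fL{\mathfrak L}
\def\fS{\mathfrak S}
\def\ov{\overline}
\def\eps{\varepsilon}
\def\Im{{\sf Im}\,}

\begin{document}

\title[Holomorphic extension of finitely smooth CR-mappings]
{Holomorphic extension of finitely smooth CR-mappings into real-analytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Reflection principle, CR-map, finite smoothness, subanalytic family}
\maketitle

\section{Introduction and results}

In one variable the reflection principle asks very little of a map. If it is holomorphic on one side of a real-analytic curve and has continuous boundary values in a second such curve, then it continues across. For a CR-map $f\colon M\to M'$, with $M\subset\C^N$ and $M'\subset\C^{N'}$ real-analytic, holomorphic extension depends both on the geometry and on the number of derivatives that $f$ is known to have. The main geometric obstruction is the set $\cE'$ of points of $M'$ lying on a germ of a complex curve contained in $M'$. {\sc Meylan-Mir-Zaitsev} \cite[Theorem 1.1]{MMZ2} showed that there is no other when $M$ is minimal, $M'$ is real-algebraic and $f$ is $\cC^\infty$-smooth.

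We show here that {\em finitely many derivatives suffice, their number being independent of the map}. Moreover, the target may be any real-analytic set, by which we mean a closed real-analytic subset of an open set in $\C^{N'}$.

\begin{Thm}\label{main}
Let $M\subset\C^N$ be a real-analytic CR-submanifold that is minimal at $p\in M$, let $M'\subset\C^{N'}$ be a real-analytic set and let $p'\in M'$. There exists an integer $k$ such that every germ of a $\cC^k$-smooth CR-map $f\colon(M,p)\to(M',p')$ has at least one of the following properties:
\begin{enumerate}
\item[(i)] $f$ is the restriction of a holomorphic map defined near $p$ in $\C^N$;
\item[(ii)] $f$ takes its values in $\cE'$.
\end{enumerate}
The same $k$ serves for all pairs of base points close to $(p,p')$.
\end{Thm}

To our knowledge, the existence of $k$ is new already for the real-algebraic targets of \cite{MMZ2}. In that case only the degree of the target matters:

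\begin{Cor}\label{alg}
If $M'$ is defined by real polynomials of degree at most $D$, then $k$ in Theorem~{\rm\ref{main}} can be chosen to depend only on $(M,p)$, $N'$ and $D$.
\end{Cor}

A compact real-analytic set has $\cE'=\emptyset$ by {\sc Diederich-Forn\ae ss} \cite{DF}. The local uniformity of $k$ therefore gives:

\begin{Cor}
Let $M\subset\C^N$ be a compact, everywhere minimal, real-analytic CR-submanifold and $M'\subset\C^{N'}$ a compact real-analytic set. For some $k$, all $\cC^k$-smooth CR-maps from open subsets of $M$ into $M'$ are real-analytic.
\end{Cor}

For finitely smooth maps with $N'>N$, extension at every point was obtained by {\sc Baouendi-Huang-Rothschild} \cite{BHR} and {\sc Mir} \cite{M1} for maps from hypersurfaces into spheres. For $\cC^\infty$-smooth maps between strictly pseudoconvex real-analytic hypersurfaces with $N'<2N$, it is due to {\sc Pinchuk-Sukhov} \cite{PS}. The analogue of the alternative (i), (ii) for formal maps is a theorem of {\sc Lamel-Mir} \cite{LM}.

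Examples \ref{ex1} and \ref{ex2} show that $k$ must depend on $M'$ and also on $M$, even when $N=2$ and $N'=3$. With a smoothness that depends on the dimension alone, the alternative still holds up to a null set:

\begin{Thm}\label{ae}
Let $M,p,M',p'$ be as in Theorem~{\rm\ref{main}} and let $f\colon(M,p)\to(M',p')$ be a germ of a $\cC^{N'}$-smooth CR-map. Then $f$ takes its values in $\cE'$, or $f$ is real-analytic near $p$ outside a closed set of measure zero.
\end{Thm}

The earlier results under smoothness assumptions of this kind, by {\sc Forstneri\v c} \cite{F}, {\sc Huang} \cite{Hu} and, for general targets, {\sc Mir} \cite{M2}, give analyticity on a dense open subset.

Our method also applies to some targets that are filled with complex curves. A generic submanifold is {\em holomorphically nondegenerate} if no nonzero germ of a holomorphic vector field has its real and imaginary parts tangent to it.

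\begin{Cor}\label{hnd}
Let $M,M'\subset\C^N$ be generic real-analytic submanifolds of the same dimension through $p$ and $p'$, with $M$ holomorphically nondegenerate and minimal at $p$. For some $k$, every germ of a $\cC^k$-smooth CR-map $(M,p)\to(M',p')$ whose Jacobian determinant is not identically zero extends holomorphically near $p$.
\end{Cor}

Theorem \ref{main} and its corollaries come from a statement in which the additional smoothness is needed at one point only. Call $f$ {\em deformable} at $q\in M$ if there is a complex submanifold $X\subset\C^N\times\C^{N'}$ of dimension greater than $N$, projecting submersively to $\C^N$, such that the graph $\Gamma_f$ satisfies
$$\Gamma_f\subset X\cap(M\times\C^{N'})\subset M\times M'\quad\text{near }(q,f(q)).$$
This is an open condition, and it implies $f(q)\in\cE'$.

\begin{Thm}\label{general}
Let $M,p,M',p'$ be as in Theorem~{\rm\ref{main}}. There exists $k$ with the following property. Let $f\colon(M,a)\to M'$ be a germ of a $\cC^{N'}$-smooth CR-map with $(a,f(a))$ close to $(p,p')$, and suppose that
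$$f(z)=T(z)+O(|z-a|^k),\quad z\in M,$$
for a holomorphic polynomial map $T$. Then $f$ extends holomorphically near $a$, or $f$ is deformable on a dense open subset of a neighborhood of $a$.
\end{Thm}

Deformability is the straightening property of \cite[Theorem 1.8]{MMZ2}. That theorem also places the sets $X\cap(M\times\C^{N'})$ in one real-analytic subset of $M\times M'$, which we do not claim. Our proof does not give an effective value of $k$.

The argument of \cite{MMZ2} rests on transcendence degrees, and we use subanalytic families in their place. In \S\ref{lim} we prove two lemmas on limits in such families. In \S\ref{reg} we show that, in the absence of deformations, the jets of all holomorphic maps along Segre chains lie on the analytic sets of one family. This step builds on the iterated reflections of {\sc Zaitsev} \cite{Z}, {\sc Lamel-Mir} \cite{LM} and {\sc Mir-Zaitsev} \cite{MZ}. The main step is in \S\ref{scal}--\ref{grow}: in the coordinates of {\sc Nagel-Stein-Wainger} \cite{NSW}, a ball on which $f$ is holomorphic can be traded for a nearby ball of twice the radius. This bounds the order of contact of $f$ with the members of any given subanalytic family of holomorphic maps. In \S\ref{proofs} we find a member that exceeds the bound, and so equals $f$.

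\section{Preliminaries and examples}

\subsection{CR-submanifolds and Segre chains}
A real-analytic CR-submanifold is locally generic in a complex submanifold. We therefore assume that $M$ is generic, of dimension $m$ and CR-dimension $n\ge1$. We take $p=0$ and $p'=0$, and shrink $M$ so that it is minimal everywhere. Taking a sum of squares, we write $M'=\{\rho(w,\bar w)=0\}$ near $0$ with one real-valued function. For holomorphic $u$ we put $\bar u(x)=\ov{u(\bar x)}$. Euclidean balls are denoted by $B(x,r)$, and $B_\R(r)=B(0,r)\cap\R^m$.

The facts in this subsection can be found in \cite{BER}. A continuous CR-function on a connected open part of $M$ that vanishes near a point vanishes identically; we call this {\em unique continuation}. Real-analytic CR-functions extend holomorphically. If $G$ is a CR-function of class $\cC^l$, $l\ge1$, then $dG=\sum\partial_jG\,dz_j$ with CR-functions $\partial_jG$ of class $\cC^{l-1}$, and $G$ has a holomorphic Taylor polynomial of order $l$ at each point.

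The complexification $\cM\subset\C^N_z\times\C^N_\zeta$ contains $M$ as the set of points $(q,\bar q)$. Functions of $z$ are regarded as functions on $\cM$. Near $0$ there are pointwise independent holomorphic vector fields $L'=(L_1,\dots,L_n)$ and $L''=(L_{n+1},\dots,L_{2n})$ on $\cM$ such that the fields $L'$ commute and annihilate $\zeta$, the fields $L''$ commute and annihilate $z$, and $L_{n+j}=\ov{L_j}$ along $M$. By minimality, their brackets up to some length $\kappa$ span $T\cM$. Writing $L_I$ for a product of $|I|$ of these fields, we thus have, for holomorphic $u(z)$,
\begin{equation}\label{words}
\partial^\alpha u=\sum_{|I|\le\kappa|\alpha|}a_{\alpha I}L_Iu
\end{equation}
with fixed holomorphic functions $a_{\alpha I}$ on $\cM$.

Fix $s=4m+2$. For $q\in M$ and small $t=(t_1,\dots,t_s)\in(\C^n)^s$, put $\xi_0=(q,\bar q)$ and
\begin{equation}\label{chain}
\xi_i=\exp(t_i\cdot L')\xi_{i-1}\ \ (i\text{ odd}),\qquad
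\xi_i=\exp(t_i\cdot L'')\xi_{i-1}\ \ (i\text{ even}).
\end{equation}
Let $\xi(q,t)=\xi_s$. Its $z$-component $z(q,t)$ does not depend on $t_s$. We use the maximum norm for $t$. We let $\Delta=\{|t|<\tau_0\}$ be a sufficiently small polydisc and $\Delta'$ its projection to the variables $t_1,\dots,t_{s-1}$.

\subsection{Tame collections}
{\em Definable} will mean globally subanalytic. For instance, a function that is analytic near a compact box in some variables and polynomial in the others is definable over that box. A collection of sets is {\em tame} if its members are among the fibers $\{x:(a,x)\in S\}$ of a single definable set $S$. A collection of maps is tame if the collection of graphs is.

We use the basic properties of definable sets freely (see \cite{DM2}). Tameness is preserved by first-order constructions, such as projections, closures, derivatives, affine changes of coordinates and intersections with balls, and by passing to connected components. The finite members of a tame collection have bounded cardinality, and its $e$-dimensional members have locally uniformly bounded $e$-volume.

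In particular, the irreducible components of a tame collection $\fA$ of complex-analytic sets form a tame collection. If these sets have pure dimension $e$ in open subsets of $\C^e\times\C^{e'}$, a {\em section} of $\fA$ is a holomorphic map from a ball in $\C^e$ to $\C^{e'}$ whose graph lies in a member of $\fA$. The graph is then an irreducible component of that member over the ball, so the sections form a tame collection. We need four more facts.

\smallskip
(T1) Give the closed subsets of a definable open set the compact metrizable topology of Kuratowski convergence. The limits of sequences from a tame collection form a tame collection (see \cite{LS}; the unbounded case reduces to the bounded one by a semialgebraic homeomorphism). If the members are complex-analytic of pure dimension $e$, so are the nonempty limits, by the volume bound and {\sc Bishop}'s theorem (see \cite{Ch}).

(T2) The common zero set of any family of definable real-analytic functions on a definable real-analytic manifold is that of a finite subfamily \cite{DM1,DM2}.

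(T3) Let $u(y,\tau)$ be bounded and definable on $\R^e\times(0,1)$. There are an integer $b\ge1$ and a finite decomposition of $\R^e$ into analytic cells such that, on each cell, $u$ has a convergent expansion $\sum_{j\ge0}c_j(y)\tau^{j/b}$ for $0<\tau<\tau(y)$, with all $c_j$ definable and real-analytic. This is the Puiseux expansion with parameters given by the preparation theorem \cite{LR}; see also \cite{DM1}.

(T4) In a tame collection of holomorphic functions on balls, the nonzero members have bounded orders of vanishing. For $0<\theta<\theta'<1$ there is $C$ such that each member $u$ defined on $B(x,r)$ satisfies
$$\sup_{B(x,\theta'r)}|u|\le C\sup_{B(x,\theta r)}|u|.$$
Indeed, the nonconstant restrictions to complex lines are $\mu$-valent for a fixed $\mu$. By {\sc Cartwright}'s theorem (see \cite[Chapter 2]{Ha}), a $\mu$-valent function $\sum a_j\lambda^j$ on the unit disc is bounded by $C_\mu(1-|\lambda|)^{-2\mu}\max_{j\le\mu}|a_j|$. Cauchy's inequalities now give the estimate.

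\subsection{Examples}
The principal branch of $z_2^{k+1/2}$ is of class $\cC^k$ on $\{\Im z_2\ge0\}$. Hence $f_k(z)=(z_1,z_2,z_2^{k+1/2})$ is a $\cC^k$-smooth CR-map on each source hypersurface below. It does not extend holomorphically near $0$.

\begin{Exa}\label{ex1}
The map $f_k$ sends the fixed hypersurface $\{\Im z_2=|z_1|^2\}$ into
$$\{w\in\C^3:\Im w_2=|w_1|^2+|w_3^2-w_2^{2k+1}|^2\}.$$
On a holomorphic disc in this target the right-hand side is harmonic. So $w_1$ and $w_3^2-w_2^{2k+1}$ are constant, and then so are $w_2$ and $w_3$. Thus $\cE'=\emptyset$, and $k$ in Theorem \ref{main} must depend on the target.
\end{Exa}

\begin{Exa}\label{ex2}
The map $f_k$ also sends $\{\Im z_2=|z_1|^2+|z_2|^{4k+2}\}$, which is strictly pseudoconvex near $0$, into the fixed hypersurface $\{\Im w_2=|w_1|^2+|w_3|^4\}$. Again $\cE'=\emptyset$, so $k$ must depend on the source.
\end{Exa}

\section{Limits in a tame collection of analytic sets}\label{lim}

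In this section $D\subset\C^e_t$ and $V\subset\C^{e'}_u$ are definable domains containing the origin, and $\fA$ is a tame collection of analytic subsets of $D\times V$ of pure dimension $e$. By (T1), we may and do assume that $\fA$ contains its nonempty limits.

\begin{Lem}\label{cont}
There is a compact collection $\fS$ of proper analytic subsets of $D$ with the following property. Let $F_\nu$ be sections of $\fA$ tending uniformly to $0$ on a fixed ball $D_0$. After passing to a subsequence, there is $\Sigma\in\fS$ such that, for every domain $O\Subset D\setminus\Sigma$ and all large $\nu$, the germs of $F_\nu$ at points of $O\cap D_0$ continue along all paths in $O$. The continuations are locally sections of $\fA$ and tend uniformly to $0$.
\end{Lem}

\begin{proof}
Let $A_\nu\in\fA$ contain the graph of $F_\nu$. Discard the components of $A_\nu$ whose projection to $D$ has generic rank less than $e$. The points where $A_\nu\to D$ is not locally biholomorphic then form an analytic set $B_\nu$ of dimension less than $e$. These sets vary in tame collections. By (T1), applied in each dimension, we may assume that $A_\nu\to A$ and $B_\nu\to B$, where $A$ is analytic of pure dimension $e$ and $B$ is analytic of smaller dimension.

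Since $A$ contains $D_0\times\{0\}$, it has $D\times\{0\}$ as a component. Let $A'$ be the union of the other components and put
$$\Sigma=\{t:(t,0)\in A'\cup B\}.$$
All sets obtained in this way form a tame collection of proper analytic subsets of $D$. By (T1), so does its closure $\fS$.

Given $O$, choose $\delta>0$ so that the compact set $\ov O\times\{|u|\le\delta\}$ lies in $D\times V$ and misses $A'\cup B$. For large $\nu$ it misses $B_\nu$, and it meets $A_\nu$ only where $|u|\le\delta_\nu$, with $\delta_\nu\to0$. The part of $A_\nu$ in $O\times\{|u|<\delta\}$ is therefore a finite unbranched covering of $O$, and the lemma follows by lifting paths.
\end{proof}

In the next lemma the domains of the sections may shrink to a point. The second half of its proof adapts the argument of {\sc van den Dries-Miller} \cite{DM1} for {\sc Tamm}'s theorem.

\begin{Lem}\label{jets}
For every $l$ there is $k$ with the following property. If the $k$-jets at $0$ of a sequence of sections $F_\nu$ of $\fA$ converge to the $k$-jet of a holomorphic germ $T$ with $T(0)\in V$, then some section $G$ of $\fA$ satisfies $G-T=O(|t|^l)$.
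\end{Lem}

\begin{proof}
We may assume that $l\ge2$ and that the graph of $F_\nu$ lies in $A_\nu$, with $A_\nu\to A\in\fA$. Translate so that $F_\nu(0)=T(0)=0$. For a generic small linear map $\ell$, the origin is isolated in $A\cap\{t+\ell u=0\}$. We use the coordinates $(x,u)$, where $x=t+\ell u$. For large $\nu$ the graphs of $F_\nu$ and $T$ are still graphs near $0$, with converging $k$-jets, and we keep their names.

Choose small polydiscs $P,P'$ with $A\cap(\ov P\times\partial P')=\emptyset$. For large $\nu$, the set $A_\nu\cap(P\times P')$ is a branched covering of $P$. By tameness its fibers, and those of $A\cap(P\times P')$, have at most $\mu_0$ points, where $\mu_0$ depends only on $\fA$. We may assume that it has $\mu\le\mu_0$ sheets $u_{\nu i}(x)$ for every $\nu$. The polynomials
$$Q_\nu(x;u,\lambda)=\prod_{i=1}^{\mu}\lambda\cdot(u-u_{\nu i}(x)),\qquad\lambda\in\C^{e'},$$
have uniformly bounded holomorphic coefficients on $P$. A subsequence converges to a polynomial $Q$ which, for each $x$, is a product of the same form over points of the fiber $A_x$. Since $Q_\nu(x;F_\nu(x),\lambda)=0$, we get $Q(x;T(x),\lambda)=O(|x|^k)$. The norm of a product of $\mu$ linear forms is comparable to the product of their norms. Hence
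\begin{equation}\label{dist}
{\rm dist}\,(T(x),A_x)=O(|x|^{k/\mu_0}).
\end{equation}

The sets $A\cap(P\times P')$ that arise in this way belong to a definable family depending only on $\fA$. Denote its parameter by $a$. Lexicographic ordering gives bounded definable maps $u_i(a,x)$, $i\le\mu_0$, that list their fibers. By (T3),
$$u_i(a,\tau x)=\sum_{j\ge0}c_{ij}(a,x)\tau^{j/b}$$
on the cells of a decomposition of the $(a,x)$-space. On each cell whose fibers over $a$ are open in $\C^e$, consider the maps
\begin{equation}\label{obstr}
c_{ij}\ \ (b\nmid j),\qquad \bar\partial_xc_{ij},\ \ \partial_x^\beta c_{ij}\ \ (b\mid j,\ |\beta|=j/b+1).
\end{equation}
By (T2) there is $j_0$, depending only on $\fA$, such that all of them vanish wherever those with $j\le j_0$ do. Take $k>\mu_0\max(l,j_0)$.

Now fix the parameter $a$ of our set. By \eqref{dist}, for each $x$ there is $i$ such that the expansions of $u_i(a,\tau x)$ and $T(\tau x)$ agree in all exponents below $k/\mu_0$. For given $i$ this is a definable condition on $x$. So one $i$ serves on an open ball $O$ with $\{a\}\times O$ inside a cell. On $\{a\}\times O$ the maps \eqref{obstr} with this $i$ vanish for $j\le j_0$, and hence for all $j$ (we choose $j_0$ to work for each $i$ separately). Consequently
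$$u_i(a,\tau x)=\sum_jG_j(x)\tau^j\qquad(x\in O,\ 0<\tau<\tau(x))$$
with holomorphic polynomials $G_j$. Rescaling $\tau$ shows that $G_j$ is homogeneous of degree $j$.

By Baire's theorem, $|G_j|\le C^{j+1}$ on a smaller ball. By Bernstein's growth inequality for polynomials, the same holds on the unit ball with a larger $C$. Thus $G=\sum G_j$ converges near $0$, and $G-T=O(|x|^l)$. Every local equation of $A$ vanishes at $(\tau x,G(\tau x))$ for $x\in O$ and small $\tau>0$. Its restriction to the graph of $G$ therefore has zero Taylor series, so this graph lies in $A$. As $l\ge2$, it is also a graph in the original coordinates, with the same order of contact.
\end{proof}

\section{Deformable maps and regular maps}\label{reg}

\subsection{Behavior at generic points}
The following proposition is in substance known (see {\sc Coupet-Pinchuk-Sukhov} \cite{CPS} and {\sc Mir} \cite{M2}). We prove it in the form we need, using this special case of \cite[Theorem 2.6]{MMZ1}: on an everywhere minimal generic real-analytic submanifold, a CR-function of the form $\Phi(z,\ov{G(z)})$, with $\Phi$ holomorphic and $G$ a continuous CR-map, extends meromorphically.

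\begin{Pro}\label{generic}
Let $f$ be a $\cC^{N'}$-smooth CR-map from a nonempty open subset of $M$ into $M'$. Then there is a point at which $f$ is deformable or extends holomorphically.
\end{Pro}

\begin{proof}
Among all complex submanifolds containing a nonempty open piece of $\Gamma_f$, choose one, $X$, of least dimension $N+e$. Since $M$ is generic, $X$ projects submersively to $\C^N$ along that piece. If $e=0$ we are done. Otherwise, after shrinking, $X=\{(z,\Psi(z,u))\}$ with $u$ in a polydisc of $\C^e$, and $f=\Psi(z,\phi(z))$, where $\phi$ consists of $e$ components of $f$. No nonzero holomorphic function of $(z,u)$ vanishes on an open piece of $\Gamma_\phi$. Indeed, the function or one of its derivatives would define a smooth hypersurface containing a smaller piece.

By a {\em relation of class $\cC^l$} we mean a locally defined function $E(z,\ov{G(z)},u)$ that vanishes for $u=\phi(z)$, where $E$ is holomorphic and $G$ is a CR-map of class $\cC^l$. From a nonzero relation we obtain, by differentiating in $u$, a relation of the same class whose $u$-differential is nonzero at some point of $\Gamma_\phi$.

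We claim that all relations of class $\cC^e$ are zero. If not, let $r\in\{1,\dots,e\}$ be maximal such that $r$ relations of class $\cC^{e+1-r}$ have independent $u$-differentials at a point of $\Gamma_\phi$. Solving them gives a splitting $u=(u',u'')\in\C^r\times\C^{e-r}$ and an identity
$$\phi'(z)=\Theta(z,\ov{G(z)},\phi''(z)).$$
Apply a real-analytic $(0,1)$ vector field to $\Theta(z,\ov{G(z)},u'')$ with $u''$ fixed. Since $\phi$ is CR, the components of the result are relations of class $\cC^{e-r}$, formed with $(z,G,\partial G)$, that do not involve $u'$. They are zero by the maximality of $r$. So $\Theta(z,\ov{G(z)},u'')$ is CR on an open part of $M\times\C^{e-r}$, and its first component is locally a quotient $a/b$ of holomorphic functions of $(z,u'')$. Then $bu_1-a$ vanishes on a piece of $\Gamma_\phi$. This contradiction proves the claim.

The claim gives $\rho(\Psi(z,u),\ov{f(z)})=0$ for all $u$. By conjugation, $\rho(\Psi(z,u),\ov{\Psi(z,u_0)})$ is a relation for each fixed $u_0$, so it is zero as well. Taking $u=u_0$ shows that $f$ is deformable.
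\end{proof}

\subsection{A finite list of reflection identities}
Let $\cM_j$ be the manifold of {\em chains} $x=(x_0,\dots,x_j)$ near $0$, that is, of sequences in $\C^N$ with $(x_i,x_{i\pm1})\in\cM$ for even $i$. It has coordinates $(x_0,t)\in\C^N\times\C^{jn}$. If $x\in\cM_{j+1}$, then $(\bar x_1,\dots,\bar x_{j+1})\in\cM_j$. For a holomorphic germ $h\colon(\C^N,q)\to\C^{N'}$, put $h_i=h$ for even $i$ and $h_i=\bar h$ for odd $i$. We always take $q\in M$ and $h(q)$ in small fixed neighborhoods of $0$. They will be shrunk finitely many times, independently of $h$.

An {\em expression} is a function $E(x,W,w)$ of $x\in\cM_j$, $w\in\C^{N'}$ and finitely many variables $W_{i\alpha}\in\C^{N'}$, $1\le i\le j$, $\alpha\in\mathbb N^N$. It is required to be a polynomial in the $W_{i\alpha}$ with $\alpha\ne0$, with coefficients holomorphic near $0$ in the other variables. Substituting $W_{i\alpha}=\partial^\alpha h_i(x_i)$ gives a function $E^h(x,w)$, defined for $x$ near $(q,\bar q,q,\dots)$. We call $E$ an {\em equation} for $h$ if $E^h(x,h(x_0))\equiv0$. An $r$-tuple $E$ of equations is a {\em system of rank $r$} for $h$ if $\partial_wE^h(x,h(x_0))$ has generic rank $r$.

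\begin{Pro}\label{list}
For $0\le r\le N'$ there is a finite set $\cS_r$ of $r$-tuples of expressions with the following property. If a holomorphic germ $h$ at $q$ sends $M$ into $M'$ and is deformable at no point near $q$, then $\cS_r$ contains a system of rank $r$ for $h$.
\end{Pro}

\begin{proof}
For $r=0$ take the empty tuple. Let $r<N'$, let $E\in\cS_r$ be defined on $\cM_j$, and let $\delta$ be an $r\times r$ minor of $\partial_wE$. Cramer's rule gives vector fields $V_1,\dots,V_{N'-r}$ in the variable $w$, with expressions as coefficients, that annihilate $E$ and are independent where $\delta\ne0$. Define fields $V_a^*$ in a variable $\omega$ by replacing each coefficient $b$ with $\bar b(x_1,\dots,x_{j+1},(W_{i+1,\alpha}),\omega)$. Products of these fields are denoted by $V_I$ and $V^*_J$. Consider three groups of expressions $G$:
\begin{enumerate}
\item[(a)] the first-order total derivatives of the components of $E$ with respect to $t$, with $x_0$ and $w$ fixed;
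\item[(b)] $\rho(w,W_{10})$;
\item[(c)] $V_J^*\rho(w,\omega)|_{\omega=W_{10}}$, for all $J$.
\end{enumerate}
By (T2) there is $l$ such that, in each group, all $V_IG$ vanish wherever those with $|I|,|J|\le l$ do. Let $\cS_{r+1}$ consist of the tuples $(E,V_IG)$ with $|I|,|J|\le l$, for all choices of $E$ and $\delta$.

Suppose that $E$ is a system of rank $r$ for $h$, that $\delta^h(x,h(x_0))\not\equiv0$, and that $\cS_{r+1}$ contains no system of rank $r+1$ for $h$. We must show that $h$ is deformable at points arbitrarily close to $q$. Where the minor is nonzero, let $X_x$ be the germ at $h(x_0)$ of the manifold $\{w:E^h(x,w)=0\}$.

{\em If all members $G$ of a group are equations for $h$, then each $G^h(x,\cdot)$ vanishes on $X_x$.} Otherwise some $V_IG$ with $|I|,|J|\le l$ is not an equation. Take $|I|$ minimal and write $V_I=V_aV_{I'}$. Then $(E,V_{I'}G)$ is a system of rank $r+1$, which we have excluded.

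The members of (a) are equations, because $h(x_0)$ does not depend on $t$. Hence the fields $\partial/\partial t$ are tangent to $\{E^h=0\}$ near the points $(x,h(x_0))$ in question. For fixed $x_0$ the values of $t$ with nonzero minor form a connected set, so $X_x$ depends only on $z=x_0$. We obtain a holomorphic family of germs $X_z\ni h(z)$ of dimension $N'-r>0$, defined for $z$ outside a proper analytic subset $Z$ of a neighborhood of $q$.

The expression (b) is an equation, because $h(M)\subset M'$. Hence $\rho(\cdot,\bar h(\zeta))$ vanishes on $X_z$ for generic $(z,\zeta)\in\cM$. By conjugation, $\rho(h(z),\cdot)$ vanishes on the complex conjugate $X^*_\zeta$ of $X_{\bar\zeta}$. For generic $x$ the fields $V_a^*$ span the tangent bundle of $X^*_{x_1}$. So the members of (c) are equations, and they too vanish on $X_z$. This means that $\rho=0$ on $X_z\times X_\zeta^*$ for generic $(z,\zeta)\in\cM$. By continuity, $X_z\subset M'$ for $z\in M\setminus Z$. Thus $h$ is deformable on $M\setminus Z$, which is dense near $q$.
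\end{proof}

We call a holomorphic germ $h$ {\em regular} if $\cS_{N'}$ contains a system of rank $N'$ for it. A CR-map is {\em regular at $q$} if it extends to a regular germ at $q$. By the identity theorem, regularity is preserved under analytic continuation along paths in $M$, as long as the points and the values stay in our fixed neighborhoods of $0$.

\subsection{Jets along Segre chains}
Let $l_0$ bound $|\alpha|$ for the variables $W_{i\alpha}$ occurring in $\cS_{N'}$. In \eqref{chain}, let $y_i$ be the $z$-component of $\xi_i$ for odd $i$ and its $\zeta$-component for even $i$. For a holomorphic germ $h$ at $q$, put
$$F_h(t_1,\dots,t_{s-1})=\big(\partial^\alpha h_i(y_i)\big)_{1\le i<s,\ |\alpha|\le l_0(s-1-i)}.$$
The last block of $F_h$ is $h(z(q,t))$. The values lie in a product $V$ of small fixed polydiscs (for $\alpha=0$) and copies of $\C^{N'}$ (for $\alpha\ne0$).

\begin{Pro}\label{sets}
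There is a tame collection $\fA$ of analytic subsets of $\Delta'\times V$ of pure dimension $n(s-1)$ such that, for every regular germ $h$, the map $F_h$ is a section of $\fA$ near $0$.
\end{Pro}

\begin{proof}
Let $E\in\cS_{N'}$ be a system for $h$, defined on $\cM_j$ with $j\ge2$. Precede $y_1$ by an initial chain $y_{1-j},\dots,y_0$ close to $(\dots,q,\bar q)$, and start \eqref{chain} from $(y_{-1},y_0)$. As the initial chain and $t$ vary, each window $(y_i,y_{i-1},\dots,y_{i-j})$, $1\le i<s$, fills an open subset of $\cM_j$ or of its conjugate. Hence, for a generic initial chain, the determinant of $\partial_wE^h(x,h(x_0))$, or its conjugate, is not identically zero in $t$ on any of these windows.

Apply $\partial_{x_0}^\alpha$, $|\alpha|\le l_0(s-1-i)$, to $E^h(x,h(x_0))=0$ and evaluate on the $i$th window, using the conjugate identity for even $i$. At the points preceding $y_i$, only derivatives of order at most $l_0(s-i)$ occur. We get a square system $H(t,u)=0$ satisfied by the perturbed map $F_h$. Its parameters are the initial chain and finitely many derivatives of $h$ and $\bar h$ on it. Order the unknowns by $i$ and then by $|\alpha|$. The matrix $\partial_uH$ is then block triangular, and its diagonal blocks are the matrices just considered. So the graph lies in the closure in $\Delta'\times V$ of
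$$\{H=0,\ \det\partial_uH\ne0\}.$$
These closures are analytic of pure dimension $n(s-1)$. They form a tame collection as $E$ and the parameters vary. Let $\fA$ consist of their nonempty limits, and let the initial chain tend to $(\dots,q,\bar q)$.
\end{proof}

\section{Nonisotropic coordinates}\label{scal}

Let $Y_i$ run through the iterated brackets, of length $d_i\le\kappa$, of the real and imaginary parts of the fields $L_j|_M$. Extend them holomorphically to $\cM$, and put $Y_i^R=R^{d_i}Y_i$. After multiplying the $L_j$ by a small constant, we may assume that $\sum|Y_i|\le1$. Let $d(q,q')$ be the infimum of those $R$ for which some path $\gamma\colon[0,1]\to M$ from $q$ to $q'$ satisfies $\gamma'=\sum a_iY_i^R$ with $|a_i|\le1$. Near $0$ this is a metric that defines the usual topology, and $|q-q'|\le d(q,q')$. Its balls $B_d$ satisfy the doubling condition for Lebesgue measure \cite{NSW}.

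We need the charts of \cite{NSW} in the complex domain. Given $q\in M$ near $0$ and $0<R\le1$, number the fields so that $|\det(Y_1^R,\dots,Y_m^R)(q)|$ is maximal, and put
$$\psi(x)=\psi_{q,R}(x)=\exp\Big(\sum_{i\le m}x_iY_i^R\Big)q\in\cM,\qquad x\in\C^m.$$
This map sends real points to $M$, and $|\psi(x)-q|\le R|x|$.

\begin{Lem}\label{chart}
There is $\eta_0\in(0,1)$ such that each $\psi_{q,R}$ is locally biholomorphic on $B(0,\eta_0)$. Uniformly in $q$ and $R$, all the fields $\psi^*Y_i^R$ are bounded there, and the matrix of the first $m$ of them is within $1/2$ of the identity.
\end{Lem}

\begin{proof}
Each $[Y_i,Y_j]$ is a combination, with holomorphic coefficients, of the $Y_l$ with $d_l\le d_i+d_j$. So $[Y_i^R,Y_j^R]$ is a combination of the $Y_l^R$ with uniformly bounded coefficients. Let $\Phi_\tau$ be the flow of $\sum x_iY_i^R$, and write $P_l(\tau)=(\Phi_\tau^*Y_l^R)(q)$ in the basis $Y_1^R(q),\dots,Y_m^R(q)$. By Cramer's rule the entries of $P_l(0)$ have modulus at most $1$. The $P_l$ satisfy a linear differential system with coefficients $O(|x|)$, so $P_l(\tau)=P_l(0)+O(|x|)$ for $0\le\tau\le1$. Since
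$$\partial_{x_i}\psi(x)=d\Phi_1(q)\int_0^1P_i(\tau)\,d\tau,$$
the differential of $\psi$ is invertible for small $|x|$, and $\psi^*Y_l^R=P_l(0)+O(|x|)$.
\end{proof}

Lifting paths by $\psi$, and mapping segments by $\psi$, we find a constant $C_0$ such that, for $\delta\le\eta_0$ and $x,x'\in B_\R(\eta_0)$,
\begin{equation}\label{box}
\begin{gathered}
B_d(q,\delta R/C_0)\subset\psi(B_\R(\delta))\subset B_d(q,R),\\
d(\psi(x),\psi(x'))\le C_0R|x-x'|^{1/\kappa}.
\end{gathered}
\end{equation}

Let $\fL$ be the closure of the set of all systems $\Lambda=(\psi^*(RL_j))_{j\le2n}$ under locally uniform convergence on $B(0,\eta_0)$. It is compact. Every $\Lambda\in\fL$ consists of two groups of $n$ commuting fields, conjugate along $\R^m$, whose brackets span $\C^m$ at every point by Lemma \ref{chart}. The $\Lambda_j$ are pointwise independent, because $d\psi=O(R)$. For small $\tau_0$, formula \eqref{chain}, with $\Lambda$ in place of $L$ and starting point $0$, defines a map $v^\Lambda\colon\Delta\to B(0,\eta_0/2)$ that depends continuously on $\Lambda$. If $\Lambda$ comes from $\psi_{q,R}$, then
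$$\psi_{q,R}(v^\Lambda(t))=\xi(q,Rt).$$
Each $v^\Lambda$ vanishes on the linear space of chains that retrace their steps,
$$\Pi=\{(t_1,\dots,t_{2m},0,-t_{2m},\dots,-t_1,0)\}.$$
The next lemma is a uniform version of the Segre set criterion of {\sc Baouendi-Ebenfelt-Rothschild} \cite{BER}.

\begin{Lem}\label{inverse}
For $0<\tau\le\tau_0$ there are $\eta>0$ and a finite open cover of $\fL$ with the following property. For each set of the cover there are $t^*\in\Pi$ and a coordinate projection $\pi\colon\C^{ns}\to\C^{ns-m}$, not involving $t_s$, such that $(v^\Lambda,\pi)$ has a holomorphic inverse branch
$$\sigma^\Lambda\colon B(0,\eta)\times B(\pi t^*,\eta)\to\{|t|<\tau\},\qquad\sigma^\Lambda(0,\pi t^*)=t^*,$$
depending continuously on $\Lambda$ in that set.
\end{Lem}

\begin{proof}
If a composition of flows has constant rank less than $m$ on a small open set, then some $\Lambda_j$ is not tangent to its image, and two more steps raise the rank. So the first $2m$ steps have generic rank $m$, and $v^\Lambda$ is submersive at some $t^*\in\Pi$ with $|t^*|<\tau$. Its $t_s$-derivatives $\Lambda_{n+1},\dots,\Lambda_{2n}$ are independent. Complete them to a basis by other partial derivatives, and let $\pi$ consist of the remaining coordinates. The inverse function theorem and the compactness of $\fL$ finish the proof.
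\end{proof}

For a holomorphic germ $u$ on $\cM$ at $q\in M$, put
$$\|u\|_{q,r}=\sup_I\frac{r^{|I|}}{|I|!}\,|L_Iu(q)|.$$
This increases with $r$, and tends to $|u(q)|$ as $r\to0$. The Taylor coefficients of $u(\xi(q,t))$ have the form $L_Iu(q)/\beta!$ with $|I|=|\beta|$. Hence, if the norm is finite, the Taylor series converges and
\begin{equation}\label{taylor}
|u(\xi(q,t))|\le2\|u\|_{q,r}\qquad\text{for }|t|<r/(2ns).
\end{equation}

\begin{Lem}\label{norms}
Let $\psi=\psi_{q,R}$. The following hold with constants independent of $q$, $R$ and $u$.
\begin{enumerate}
\item[(i)] For $0<\theta\le1$ there is $\beta(\theta)>0$ such that, if $u(\xi(q,\cdot))$ extends holomorphically to $|t|<\theta R/(2ns)$ with bound $A$, then $u\circ\psi$ extends to $B(0,\beta(\theta))$ with bound $A$. In particular one may take $A=2\|u\|_{q,\theta R}$ when this is finite.
\item[(ii)] There is $c_0\in(0,1)$ such that, if $x$ is real and $u\circ\psi$ is holomorphic on $B(x,\delta)\subset B(0,\eta_0)$ with bound $A$, then $\|u\|_{\psi(x),c_0\delta R}\le A$.
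\end{enumerate}
\end{Lem}

\begin{proof}
For (i), apply Lemma \ref{inverse} with $\tau\le\theta/(2ns)$. The extension $U(t)$ of $u(\xi(q,Rt))$ equals $u\circ\psi\circ v^\Lambda$ near the segment $[0,t^*]$, on which $v^\Lambda=0$. So $U(\sigma^\Lambda(x,\pi t^*))$ extends $u\circ\psi$. For (ii), Cauchy's inequality on $|I|$ nested balls gives $R^{|I|}|L_Iu(\psi(x))|\le(C|I|/\delta)^{|I|}A$.
\end{proof}

Suppose that $u$ in (i) is the germ of a continuous CR-function on $M\cap B(q,R)$. The extension is annihilated by $\Lambda_{n+1},\dots,\Lambda_{2n}$, so by unique continuation it agrees on $B_\R(\beta(\theta))$ with the pull-back of that function.

\section{Enlarging a ball of holomorphic extension}\label{grow}

In this section CR-maps are only assumed continuous. A pair $(q,r)$ is {\em admissible} for $f$ if $f$ is regular at $q$ and $\|f\|_{q,r}\le1$. The essential feature of the next lemma is that $c$ does not depend on $K$.

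\begin{Lem}\label{key}
There are $\eta,c>0$ with the following property. Let $K\ge1$, $q_\nu\to0$, $r_\nu\to0$, $R_\nu=Kr_\nu$ and $\psi_\nu=\psi_{q_\nu,R_\nu}$. Let $f_\nu$ be CR-maps on $M\cap B(q_\nu,R_\nu)$ with $\sup|f_\nu|\to0$, for which $(q_\nu,r_\nu)$ is admissible. Let $g_\nu\colon B(q_\nu,R_\nu)\to\C^{N'}$ be holomorphic maps from a tame collection. Then, along a subsequence:
\begin{enumerate}
\item[(i)] for each $x$ in a dense subset of $B_\R(\eta)$, the map $f_\nu$ is regular at $\psi_\nu(x)$ for large $\nu$;
\item[(ii)] for one such point $x'$, the points $q'_\nu=\psi_\nu(x')$ satisfy
$$\|f_\nu\|_{q'_\nu,cR_\nu}\to0,\qquad
\|f_\nu-g_\nu\|_{q'_\nu,cR_\nu}=O\big(\|f_\nu-g_\nu\|_{q_\nu,r_\nu}\big).$$
\end{enumerate}
\end{Lem}

\begin{proof}
{\em Step 1: the constants.} Enlarge the collection of Proposition \ref{sets} by substituting $Rt$ for $t$, $0<R\le1$, by multiplying the coordinates with $\alpha\ne0$ by arbitrary positive constants, and by taking limits. It remains tame. Let $\fS$ be given by Lemma \ref{cont}. We regard its members as subsets of $\Delta$ that do not depend on $t_s$. Take $\eta$ and $\sigma^\Lambda$ from Lemma \ref{inverse} with $\tau=\tau_0$.

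For $\Lambda\in\fL$ and $\Sigma\in\fS$, the proper analytic set $(\sigma^\Lambda)^{-1}(\Sigma)$ cannot contain all points $(x,y)$ with $x$ real. So there are a real $x'$, a point $y$ and $c_1>0$ with
\begin{equation}\label{free}
\ov{B(x',c_1)}\subset B(0,\eta),\qquad
\sigma^\Lambda\big(\ov{B(x',c_1)}\times\{y\}\big)\cap\Sigma=\emptyset.
\end{equation}
This condition is open in $(\Lambda,\Sigma)$. Since $\fL\times\fS$ is compact, one $c_1$ serves for all pairs, with a suitable choice of $\sigma^\Lambda$, $x'$ and $y$. Put $c=c_0c_1$.

{\em Step 2: passage to the limit.} We may assume that the systems $\Lambda^\nu$ defined by $\psi_\nu$ converge to $\Lambda\in\fL$. Write $v_\nu\to v$ for the corresponding maps. Let $\eta_1=\min(\eta,\beta(1/K))$. By Lemma \ref{norms}, $f_\nu\circ\psi_\nu$ extends from $B_\R(\eta_1)$ to a holomorphic map $\varphi_\nu$ on $B(0,\eta_1)$ bounded by $2$. These maps tend to $0$ at real points, hence locally uniformly. By \eqref{words} the germs $(\partial^\alpha f_\nu)\circ\psi_\nu$ extend to the same ball, and so do their conjugates.

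It follows that the maps $F_{f_\nu}(R_\nu t)$ are holomorphic on a fixed ball about $0$. After multiplying their components with $\alpha\ne0$ by sufficiently small constants, depending on $\nu$, they tend uniformly to $0$. Lemma \ref{cont} now gives a subsequence and a set $\Sigma\in\fS$. Denote by $\phi_\nu$ the continuations of the last block, which is $\varphi_\nu\circ v_\nu$ near $0$. Choose $\sigma=\sigma^\Lambda$, $x'$ and $y$ as in \eqref{free}, and let $\sigma_\nu=\sigma^{\Lambda^\nu}\to\sigma$.

{\em Step 3: the exceptional set does not separate.} Put
$$\Sigma'=\{x\in B(0,\eta):\sigma(x,y)\in\Sigma\}.$$
This is a proper analytic set. The map $\sigma(\cdot,y)$ carries $\Lambda_{n+1},\dots,\Lambda_{2n}$ to the fields $\partial/\partial t_s$, so $\Sigma'$ is invariant under their local flows. If $\Sigma'\cap\R^m$ contained a real-analytic hypersurface of $\R^m$, then near a generic point of it $\Sigma'$ would be its complexification. The fields $\Lambda_{n+j}$, their conjugates $\Lambda_j$ and all their brackets would be tangent to it, which is impossible. Hence $\Sigma'\cap\R^m$ has codimension at least $2$ in $\R^m$, and $B_\R(\eta)\setminus\Sigma'$ is connected and dense in $B_\R(\eta)$.

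{\em Step 4: identification of the continuation.} Fix $x^0\in B_\R(\eta_1/2)\setminus\Sigma'$. The component $O$ of $v^{-1}(B(0,\eta_1/2))$ that contains $0$ also contains $[0,t^*]$, and therefore contains $\sigma(x^0,y)$. Join a point near $0$ to $\sigma(x^0,y)$ by a path $\gamma_0$ in the connected set $O\setminus\Sigma$. For large $\nu$, the continuation $\phi_\nu$ along $\gamma_0$ is still $\varphi_\nu\circ v_\nu$. So $\phi_\nu(\sigma_\nu(\cdot,y))=\varphi_\nu$ near $x^0$.

Given $x\in B_\R(\eta)\setminus\Sigma'$, join $x^0$ to $x$ by a path $\gamma$ in this set, and continue $\phi_\nu$ along $\sigma(\gamma,y)$. For large $\nu$, the map $\phi_\nu(\sigma_\nu(\cdot,y))$ is an analytic continuation of $\varphi_\nu$ along $\gamma$. It is annihilated by the fields $\Lambda^\nu_{n+j}$, so by unique continuation it equals $f_\nu\circ\psi_\nu$ at the real points near $\gamma$. Thus $f_\nu$ is real-analytic along a path in $M$ from $q_\nu$ to $\psi_\nu(x)$, and it is regular at the end point. This proves (i).

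{\em Step 5: the estimates.} Take $x=x'$. By \eqref{free}, $\phi_\nu$ continues to a fixed simply connected neighborhood of $\sigma(\ov{B(x',c_1)}\times\{y\})$ and tends to $0$ there. Lemma \ref{norms}\,(ii), applied to $\phi_\nu(\sigma_\nu(\cdot,y))$, gives the first assertion of (ii).

For the second, consider $u_\nu(t)=\phi_\nu(t)-g_\nu(z(q_\nu,R_\nu t))$. By \eqref{taylor}, $|u_\nu|\le2\|f_\nu-g_\nu\|_{q_\nu,r_\nu}$ on a fixed ball about $0$. The branches of the maps $u_\nu$ on balls form a tame collection. Apply (T4) to a fixed finite sequence of overlapping balls that follows $\gamma_0$ and $\sigma(\gamma,y)$ and then covers $\sigma(\ov{B(x',c_1)}\times\{y\})$. Near this compact set we obtain $u_\nu=O(\|f_\nu-g_\nu\|_{q_\nu,r_\nu})$, and Lemma \ref{norms}\,(ii) applies again.
\end{proof}

From now on we fix $K=\max(1,2/c)$.

\begin{Pro}\label{double}
Let $\fG$ be a tame collection of $\C^{N'}$-valued holomorphic maps on balls in $\C^N$, containing the zero maps. There are $\eps\in(0,1)$ and $C\ge1$ with the following property. Suppose that $|q|<\eps$ and $r<\eps$, that $f$ is a CR-map on $M\cap B(q,Kr)$ with $|f|<\eps$ for which $(q,r)$ is admissible, and that $g\in\fG$ is defined on $B(q,Kr)$. Then there is an admissible pair $(q',2r)$ with
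$$d(q,q')<Kr,\qquad\|f-g\|_{q',2r}\le C\|f-g\|_{q,r}.$$
\end{Pro}

\begin{proof}
Counterexamples with $\eps=1/\nu$ and $C=\nu$ would contradict Lemma \ref{key}, since $cK\ge2$.
\end{proof}

If $f$ is regular at $q^0$ and $|f(q^0)|<1$, then $(q^0,2^{-j}r)$ is admissible for large $j$. Applying the proposition $j$ times with $g=0$, we find that
\begin{equation}\label{up}
\text{there is an admissible pair $(q,r)$ with }d(q,q^0)\le Kr,
\end{equation}
provided that $B(q^0,2Kr)\subset B(0,\eps)$ and that $f$ is defined, with $|f|<\eps$, on the part of $M$ in this ball.

\begin{Pro}\label{contact}
Let $\fG,\eps,C$ be as above. Let $f$ be a germ of a CR-map at $a\in M$, with $|a|<\eps$ and $|f(a)|<\eps$, that is regular at points arbitrarily close to $a$. Let $g$ be a holomorphic germ at $a$ with $f-g=O(|z-a|^k)$ on $M$.
\begin{enumerate}
\item[(i)] For some $\theta\in(0,1)$ and all small $r$, there is an admissible pair $(q_r,r)$ with $d(q_r,a)\le2Kr$ and $\|f-g\|_{q_r,\theta r}=O(r^{k/2})$.
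\item[(ii)] If $g\in\fG$ and $2^{k/2}>C$, then $f=g$ near $a$.
\end{enumerate}
\end{Pro}

\begin{proof}
The pairs in (i) exist by \eqref{up}. By Lemma \ref{norms}\,(i), the maps $(f-g)\circ\psi_{q_r,r}$ are holomorphic and uniformly bounded on $B(0,\beta(1))$. They are $O(r^k)$ at real points. The two-constants theorem, applied in one variable at a time, shows that they are $O(r^{k/2})$ on a fixed smaller ball. Lemma \ref{norms}\,(ii) gives (i).

For (ii), choose a connected neighborhood of $a$ in $M\cap B(0,\eps)$ on which $f$ and $g$ are defined and $|f|<\eps$. Fix $r_0$ so small that it contains $M\cap B(a,4Kr_0)$ and that $g$ is defined on $B(a,4Kr_0)\subset B(0,\eps)$. For large $j$, define $r$ by $\theta r=2^{-j}r_0$ and apply Proposition \ref{double} $j$ times, starting from $(q_r,\theta r)$. We reach an admissible pair $(q^j,r_0)$ with $d(q^j,a)\le2Kr_0$ and
$$\|f-g\|_{q^j,r_0}=O\big(C^j2^{-jk/2}\big)\longrightarrow0.$$
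By Lemma \ref{norms}\,(i) and \eqref{box}, the supremum of $|f-g|$ on a $d$-ball of fixed radius about $q^j$ tends to $0$. So $f=g$ near an accumulation point of the $q^j$, and unique continuation completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{ae}, \ref{general} and of the corollaries}\label{proofs}

It remains to construct the holomorphic maps with which $f$ is to be compared. It is important that the collection $\fG$ below is chosen before $l$.

\begin{Pro}\label{compare}
There is a tame collection $\fG$ of holomorphic maps such that for every $l$ there is $k_1$ with the following property. Let $h_\nu$ be regular germs at points $q_\nu\to a$, whose $k_1$-jets converge to the $k_1$-jet at $a$ of a polynomial map $T$, with $a$ and $T(a)$ in fixed small neighborhoods of $0$. Then some $g\in\fG$ satisfies $g-T=O(|z-a|^l)$.
\end{Pro}

\begin{proof}
Let $\fA$ be as in Proposition \ref{sets} and let $l'\ge\kappa l$ be large. The jets at $0$ of $F_{h_\nu}$ of order $k_1-l_0s$ converge to that of $F_T$. If $k_1$ is large in terms of $l'$, Lemma \ref{jets} gives a section of $\fA$ whose last block $\phi$ satisfies
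$$\phi(t)=T(z(t))+O(|t|^{l'}),\qquad z(t):=z(a,t).$$
The coefficients of the forms $d\phi_i\wedge dz_1(t)\wedge\dots\wedge dz_N(t)$ vanish at $0$ to order at least $l'-1$. They belong to a tame collection that does not depend on $l'$, $a$ or $T$. By (T4) they vanish identically once $l'$ exceeds a fixed bound.

By Lemma \ref{inverse}, there is $t^*\in\Pi$, as small as we wish, at which $z(t)$ is submersive. Near $t^*$ we then have $\phi=g\circ z$ for a holomorphic germ $g$ at $a$. Over a small ball about $a$, the graph of $g$ coincides with the image under $(z,\phi)$ of a small ball about $t^*$. All holomorphic maps obtained in this way from sections of $\fA$ form a tame collection $\fG$, independent of $l$.

Since $z(t)=a$ on $[0,t^*]$, the identity $\phi=g\circ z$ continues along this segment to a neighborhood of $0$. So $u=g-T$ satisfies $u(\xi(a,t))=O(|t|^{l'})$. The two parts of Lemma \ref{norms} give
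$$\|u\|_{a,c_0\beta(1)R}=O(R^{l'})\qquad(R\to0).$$
Hence $L_Iu(a)=0$ for $|I|<l'$, and \eqref{words} gives $u=O(|z-a|^l)$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{general}}]
Take $\fG$ from Proposition \ref{compare} and add the zero maps. Take $\eps$ and $C$ from Proposition \ref{double}. Then choose $l$ with $2^{l/2}>C$, the corresponding $k_1$, and $k>\max(l,2\kappa k_1)$. None of these choices involves $f$.

Suppose first that $f$ is regular at no point of some neighborhood of $a$. By Propositions \ref{generic} and \ref{list}, every nonempty open part of that neighborhood contains a point where $f$ is deformable. This is the second alternative.

Otherwise Proposition \ref{contact}\,(i) applies with $g=T$. It gives regular points $q_r\to a$ with $L_I(f-T)(q_r)\to0$ for $|I|\le\kappa k_1$. By \eqref{words}, the $k_1$-jets of $f$ at $q_r$ converge to that of $T$ at $a$. Proposition \ref{compare} provides $g\in\fG$ with $f-g=O(|z-a|^l)$ on $M$, and $f=g$ near $a$ by Proposition \ref{contact}\,(ii).
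\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
Take $k\ge N'$ as in Theorem \ref{general}, and let $T$ be the Taylor polynomial of $f$. If $f$ does not extend, it sends a dense subset of a neighborhood of the base point into $\cE'$. The set $\cE'$ is closed in $M'$ (see \cite{ARS}), so (ii) holds.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{ae}}]
Let $\Omega$ be the open set where $f$ is regular. If $0\notin\ov\Omega$, then $f$ takes its values in $\cE'$, as above. Assume that $0\in\ov\Omega$.

We claim that $\Omega$ is dense near $0$. If not, there are $a_\nu\to0$ with $2r_\nu:=d(a_\nu,\Omega)>0$, and $r_\nu\to0$. By \eqref{up} there are admissible pairs $(q_\nu,r_\nu)$ with $d(q_\nu,a_\nu)\le(K+3)r_\nu$. By \eqref{box}, for a large constant $K'$ we have $a_\nu=\psi_{q_\nu,K'r_\nu}(x_\nu)$ with $x_\nu\in B_\R(\eta/2)$. We may assume that the $x_\nu$ converge. Apply Lemma \ref{key}\,(i), with $K'$ in place of $K$, at a point $x$ very close to their limit. By \eqref{box} it gives points of $\Omega$ at distance less than $2r_\nu$ from $a_\nu$, a contradiction.

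Now let $a$ be any point near $0$. By the claim and \eqref{up}, for all small $r$ there is an admissible pair $(q,r)$ with $d(q,a)\le2Kr$. By Lemma \ref{norms}\,(i) and \eqref{box}, $\Omega$ contains $B_d(q,\beta(1)r/C_0)$. By the doubling property, $a$ is not a density point of $M\setminus\Omega$ with respect to $d$-balls. Lebesgue's density theorem for doubling measures shows that $M\setminus\Omega$ has measure zero near $0$.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{alg}}]
Let $\rho_b$ be the general real polynomial of degree at most $2D$ on $\C^{N'}$, with coefficient vector $b$. Take $k$ from Theorem \ref{main} for the target
$$\{(w,b):\Im b=0,\ \rho_b(w,\bar w)=0\}$$
at the origin. The translate $M'-p'$ equals $\{\rho_b=0\}$ for some $b$, which can be scaled to be arbitrarily small. Apply the theorem to $(f-p',b)$. Since $b$ is constant on every irreducible complex curve in the new target, the result follows.
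\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{hnd}}]
If $f$ does not extend, Theorem \ref{general} gives a point $q$ where $f$ is both deformable and a local diffeomorphism. Write $X=\{(z,\Psi(z,u))\}$ and $f=\Psi(z,\phi(z))$ near $q$, and let $\phi^1$ be the first-order Taylor polynomial of $\phi$ at $q$. For small $\lambda\in\C$, the maps
$$H_\lambda(z)=\Psi\big(z,\phi^1(z)+(\lambda,0,\dots,0)\big)$$
are local biholomorphisms sending $M$ onto open parts of $M'$. The derivative of $H_0^{-1}\circ H_\lambda$ at $\lambda=0$ is a nonzero holomorphic vector field with real and imaginary parts tangent to $M$. This contradicts holomorphic nondegeneracy.
\end{proof}

\end{document}
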